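\documentclass[12pt,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\LARGE Universal Optimality of Apollonian Circle Packings}
\vspace{2ex}\par
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $T$ be the curvilinear triangle between three mutually tangent circles. We compare the Apollonian packing of $T$ with all other packings of $T$, finite or infinite and of arbitrary combinatorics. For every $s>2$ it is the unique maximizer of the sum of the $s$-th powers of the radii. Among the packings which exhaust the area of $T$, it is the unique minimizer of this sum for every $s<2$ at which the sum can converge, and the unique minimizer of the entropy. These statements follow from one inequality for the heat flow in hyperbolic space, valid for packings of the sphere.
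\end{abstract}

{\bf keywords:}
circle packing, Apollonian packing, extremal problem, rigidity, heat flow, Slepian's inequality

\section{Introduction}

There are two ways to single out a circle packing in a domain. One may prescribe its pattern of tangencies, together with boundary conditions and a normalization. This is the setting of discrete conformal mapping \cite{Ste}, in which Krieg and Wegert \cite{KW} proved a rigidity theorem modelled on Schwarz' Lemma. Or one may leave the pattern free and ask which packing fills the domain best. The Apollonian packing appears in \cite{KW} as an example whose inner disks escape the rigidity theorem, and it is the obvious candidate for the second problem. Here we show that it solves that problem for a whole scale of criteria at once, each time as the only extremal.

Let $T$ be the bounded interstice of three mutually externally tangent disks. Its \emph{Apollonian packing} $\cA_T$ arises by inscribing a disk in $T$, then in each of the three new interstices, and so on. A packing of $T$ is \emph{complete} if it covers $T$ up to a set of area zero, as $\cA_T$ does.

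Since the work of Melzak \cite{Mel1,Mel2}, the efficiency of a packing has been measured by the sums $\sum r_D^s$, where $r_D$ is the radius of the disk $D$. For $s=2$ this is the covered area divided by $\pi$. A packing which uses few large disks has a small sum for $s<2$ and a large sum for $s>2$. For $\cA_T$ the sum converges precisely if $s>\delta$, where $\delta=1.30568\ldots$ is the Hausdorff dimension of the Apollonian gasket (Boyd \cite{Boyd}, Kontorovich and Oh \cite{KO}; for the value see \cite{VW}).

Earlier comparisons with other packings concern the rate at which the radii decay. Melzak asked whether any complete packing has a smaller exponent of convergence, and Wilker \cite{Wil} proved that the possible exponents form an interval. Larman \cite{Lar} bounded the dimension of the residual set from below by $1.03$; for recent accounts and related conjectures see \cite{MN,DSV}. Exponents and dimensions do not notice a change of finitely many disks, and they say nothing about finite packings. The question treated here is the exact one: \emph{for a given $s$, which packing makes the sum itself extremal?}

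The mechanism behind the answer is easiest to see in a classical inequality for Gaussian vectors \cite{Sle}.

\begin{thm}[Slepian's Inequality]\label{thm.Slepian}
Let $\xi$ and $\eta$ be centered Gaussian vectors with covariances $\gamma_{ij}$ and $\gamma'_{ij}$, where $\gamma'_{ii}=\gamma_{ii}$ and $\gamma'_{ij}\le\gamma_{ij}$. If a smooth function $\Phi$ has bounded first and second derivatives and $\Phi_{ij}\le0$ for $i\ne j$, then $\mathbb E\,\Phi(\xi)\le\mathbb E\,\Phi(\eta)$.
\end{thm}

\begin{proof}
Take $\xi$ and $\eta$ independent and put $\zeta=\sqrt{1-\theta}\,\xi+\sqrt\theta\,\eta$. Integration by parts shows that the derivative of $\mathbb E\,\Phi(\zeta)$ in $\theta$ is $\frac12\sum(\gamma'_{ij}-\gamma_{ij})\,\mathbb E\,\Phi_{ij}(\zeta)\ge0$.
\end{proof}

For disks, the Lorentzian products play the role of the covariances. They are at most $-1$ for disjoint disks and equal to $-1$ for tangent ones, which suggests that tangency is extremal.

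\begin{thm}[Universal Optimality]\label{thm.Main}
Let $\cP$ be a packing of $T$.
\begin{itemize}
\item[{\rm(i)}] If $s>2$, then $\sum_{\cP}r_D^s\le\sum_{\cA_T}r_D^s$.
\item[{\rm(ii)}] If $\cP$ is complete and $\delta<s<2$, then $\sum_{\cP}r_D^s\ge\sum_{\cA_T}r_D^s$.
\item[{\rm(iii)}] If $\cP$ is complete, then $\sum_{\cP}r_D^2\log(1/r_D)\ge\sum_{\cA_T}r_D^2\log(1/r_D)$.
\end{itemize}
Equality in any one of these inequalities, for a single $s$, implies $\cP=\cA_T$.
\end{thm}

Assertion (i) applies to every finite univalent packing in $T$, whatever its complex. In (ii) and (iii) completeness cannot be omitted, as one sees by deleting a small disk from $\cA_T$. Letting $s$ decrease to $\delta$ in (ii) recovers the exponent predicted by Melzak, with the sharp constant in the counting function (Section~\ref{sec.Remarks}). The name of the theorem is borrowed from Cohn and Kumar \cite{CK}, who use it for point configurations that are optimal for a whole family of potentials.

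The theorem will be deduced from a stronger one. Erect a half-space of hyperbolic $3$-space over each disk and start a Brownian motion. Theorem~\ref{thm.Heat} says that, given the apparent sizes of the three largest disks, the probability of being in one of the half-spaces is bounded \emph{at every time} by the corresponding probability for an Apollonian packing.

Several ideas in the proof come from elsewhere. The truncation in Section~\ref{sec.Trunc} is modelled on the simplex bound of Rogers \cite{Rog}, which Miyamoto \cite{Miy} adapted to volumes of manifolds with geodesic boundary. The comparison is that of Theorem~\ref{thm.Slepian}, and Section~\ref{sec.Slopes} uses a maximum principle for cones in the manner of Hamilton \cite{Ham}. Analysis in hyperbolic space is a standard tool for Apollonian packings, see \cite{KO}. The main new work is to establish the sign of the mixed derivatives for a function which is not known explicitly.

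\smallskip
Terminological remark. A \emph{disk} is an open round disk in the Riemann sphere, and a \emph{packing} is any family of pairwise disjoint disks. No tangencies are required.

\section{Circle Packings}

We first translate packings into the language of hyperbolic geometry.

\smallskip\noindent
{\bf Linear Forms}.
Let $\HH=\{X=(x,y,t):t>0\}$ be hyperbolic space, with boundary coordinate $z=x+iy$, distance $d$, gradient $\nabla$ and Laplacian
\[
\Delta=t^2(\partial_x^2+\partial_y^2+\partial_t^2)-t\partial_t .
\]
A \emph{linear form} is a linear combination of $1/t$, $x/t$, $y/t$ and $(|z|^2+t^2)/t$, that is, a linear function in the hyperboloid model. Linear forms carry a M\"obius invariant product of signature $(3,1)$, with
\begin{equation}\label{eq.Lin}
\nabla\ell\cdot\nabla m=\la\ell,m\ra+\ell m,\qquad\Delta\ell=3\ell .
\end{equation}
Hence, for a smooth function $\Phi$ of several linear forms,
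\begin{equation}\label{eq.Chain}
\Delta\Phi(\ell_1,\ldots,\ell_k)=\sum_{i,j}\big(\la\ell_i,\ell_j\ra+\ell_i\ell_j\big)\Phi_{ij}+3\sum_i\ell_i\Phi_i .
\end{equation}

For a disk $D$, let $\rho_D$ be the signed distance from the plane spanned by $\partial D$, negative in the half-space over $D$. Then $a_D:=\sinh\rho_D$ is a linear form. If $D$ has center $z_0$ and radius $r$, then
\begin{equation}\label{eq.aD}
a_D=\frac{|z-z_0|^2+t^2-r^2}{2rt}.
\end{equation}
Seen from $X$, the disk is a spherical cap of angular radius $\operatorname{arccot}a_D(X)$. We have $\la a_D,a_D\ra=1$, and $\la a_D,a_{D'}\ra\le-1$ for disjoint disks, with equality if they are tangent.

\smallskip\noindent
{\bf Killing Fields}.
The field $\ell\wedge m:=\ell\nabla m-m\nabla\ell$ is a Killing field, so it commutes with $\Delta$. For a linear form $n$ and a Killing field $K$,
\begin{equation}\label{eq.Wedge}
(\ell\wedge m)n=\la m,n\ra\ell-\la\ell,n\ra m,\qquad[K,\ell\wedge m]=K\ell\wedge m+\ell\wedge Km .
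\end{equation}
With respect to the reflection in a plane $\{n=0\}$, the field $n\wedge m$ is odd, and $\ell\wedge m$ is even if $\ell$ and $m$ are orthogonal to $n$.

The following observation will be called the \emph{face rule}. Suppose that a smooth function is non-negative on a convex polyhedron and vanishes on one of its faces. On that face, its derivative is non-negative along inward vectors and non-positive along outward vectors.

\smallskip\noindent
{\bf Heat Flow}.
Write $P_\tau=e^{\tau\Delta}$. For a packing $\cP$ put
\[
Q_\cP(\tau,X):=\sum_{D\in\cP}\big(P_\tau\mathbf 1_{\{a_D<0\}}\big)(X).
\]
The half-spaces are disjoint, so $0\le Q_\cP\le1$.

To control growth we use $\omega:=(1+x^2+t^2)/t$ and $h:=e^{16\tau}\omega^3$. From $|\nabla\omega|\le\omega$ and $\Delta\omega\le3\omega$ we get $\Delta\omega^3\le15\omega^3$. Since $h$ does not depend on $y$,
\begin{equation}\label{eq.Barrier}
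(\partial_\tau-\Delta)h\ge h,\qquad(\partial_\tau-\Delta)(yh)\ge yh\quad(y\ge0).
\end{equation}
On the slab $|y|\le2$ the function $\omega$ is proper, and every Killing field, together with its covariant derivative, is $O(\omega)$.

\begin{lem}\label{lem.Max}
Let $\Omega$ be a closed region in the slab $|y|\le2$, and let $U$ be continuous on $[0,\tau_1]\times\Omega$ and smooth inside. Assume that $U\le\mathrm{const}\cdot\omega^2$, that $U\le0$ for $\tau=0$ and on $\partial\Omega$, and that $\partial_\tau U\le\Delta U$ where $U>0$. Then $U\le0$.
\end{lem}

\begin{proof}
Otherwise $U/h$ has a positive maximum $\mu$, attained at an interior point of $\Omega$ and a positive time. There $(\partial_\tau-\Delta)(U-\mu h)\ge0$, contrary to \eqref{eq.Barrier}.
\end{proof}

\section{Chambers}

All Apollonian packings are M\"obius equivalent. We work with the packing $\cA$ generated by the disks
\[
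D_1=\{x<-1\},\quad D_2=\{x>1\},\quad D_3=\{|z|<1\},\quad D_4=\{|z-2i|<1\}.
\]
Their linear forms are
\[
a_1=\frac{1+x}t,\quad a_2=\frac{1-x}t,\quad a_3=\frac{|z|^2+t^2-1}{2t},\quad a_4=\frac{|z-2i|^2+t^2-1}{2t},
\]
and they satisfy Descartes' relation $(\sum a_i)^2-2\sum a_i^2=4$. Put $w_j:=\frac12\sum_ia_i-a_j$. This form is orthogonal to $a_i$ for $i\ne j$. We have $w_3=(2-y)/t$ and $w:=w_4=y/t$. Further let
\[
x_i:=\tfrac12(a_{i+1}-a_i)\quad(i=1,2,3),\qquad x_4:=w .
\]
Then $\la x_i,x_i\ra=1$,
\begin{equation}\label{eq.Gram}
\la x_1,x_2\ra=\la x_2,x_3\ra=-\tfrac12,\qquad\la x_3,x_4\ra=-1,
\end{equation}
and the remaining products vanish. The \emph{chamber} is
\[
C:=\{x_1,x_2,x_3,x_4\ge0\}=\{x\le0,\ 0\le y\le1,\ (x+1)^2+y^2+t^2\ge4\}.
\]
It is a fundamental domain of the Coxeter group $W$ generated by the reflections $\sigma_i$ in the planes $x_i=0$, and $\cA$ is the orbit of $D_1$ under $W$ (cf.\ \cite{GLMWY}). The reflections $\sigma_1,\sigma_2,\sigma_3$ generate the group $S_4$ of all permutations of $a_1,\ldots,a_4$. This group fixes the vertex $O$ of $C$ where all $a_i$ equal $1/\sqrt2$. The $24$ images of $C$ under $S_4$ form the polyhedron $F:=\{w_1,\ldots,w_4\ge0\}$, which lies in the slab $0\le y\le2$.

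\begin{lem}\label{lem.Order}
On $C$ we have $a_1\le a_2\le a_3\le a_4\le a_D$ for every other disk $D\in\cA$.
\end{lem}

\begin{proof}
Apply to $a_1$, letter by letter, a shortest word in the $\sigma_i$ which carries it to $a_D$. Since $\la a_1,x_i\ra\le0$ for all $i$, each step adds a positive multiple of some $x_i$; this is the standard relation between length and positive roots \cite[Section 5.4]{Hum}. For $j\le3$, the only $i$ with $\la a_j,x_i\ra<0$ is $i=j$. So the first three steps lead to $a_2$, $a_3$ and $a_4$.
\end{proof}

Fix a smooth non-increasing function $f$ which equals $1$ near $-\infty$ and vanishes on a neighborhood of $[0,\infty)$. The object of the next two sections is
\[
u(\tau,\cdot):=P_\tau\Big(1-\sum_{D\in\cA}f(a_D)\Big).
\]
It is invariant under $W$; in particular it is even and $2$-periodic in $y$. By Lemma~\ref{lem.Order}, its initial value on $F$ is $1-f(\min_ia_i)$. The covariant derivatives of the initial value are bounded, and hence those of $u$ are bounded on bounded time intervals. So, for Killing fields $K$ and $K'$, the functions $Ku$ and $KK'u$ solve the heat equation and are $O(\omega^2)$ on the slab.

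Since $w^2=a_1a_2+a_1a_3+a_2a_3-1$, the forms $a_1,a_2,a_3$ are coordinates on $\{y\ge0\}$, with range
\begin{equation}\label{eq.Range}
a_1+a_2>0,\qquad a_1a_2+a_1a_3+a_2a_3\ge1 .
\end{equation}
We write $u=\Phi(a_1,a_2,a_3)$, suppressing $\tau$. The function $\Phi$ is symmetric, and it is smooth up to $w=0$ because $u$ is even in $y$. The condition $y\le1$ reads $a_3\le\kappa_2(a_1,a_2)$, where
\[
\kappa_2(a_1,a_2):=\frac{a_1+a_2}4+\frac{1-a_1a_2}{a_1+a_2}.
\]
The restriction of $u$ to the plane $y=1$ is $\Psi(a_1,a_2):=\Phi(a_1,a_2,\kappa_2(a_1,a_2))$.

\section{Slopes}\label{sec.Slopes}

By \eqref{eq.Gram}, each $x_i$ is orthogonal to all others except its immediate neighbors in the list. This alone determines the signs of six first derivatives of $u$.

\begin{lem}\label{lem.Slopes}
For $1\le i<j\le4$ let $Z_{ij}:=x_i\wedge x_j$. Then $Z_{ij}u\ge0$ on $C$.
\end{lem}

\begin{proof}
Let $\mathcal K$ be the cone of non-negative combinations of the $Z_{ij}$. The even part $\pi_kK$ of a field $K$ with respect to $\sigma_k$ is obtained by replacing each $x_i$ by $x_i-\la x_i,x_k\ra x_k$. This annihilates $x_k$, adds a positive multiple of $x_k$ to $x_{k\pm1}$, and leaves the other forms unchanged. Hence $\pi_k\mathcal K\subset\mathcal K$.

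The assertion holds for $\tau=0$, because $Z_{1j}a_1=x_j$ and $Z_{ij}a_1=0$ for $i>1$.

At each point $X$, the positive definite product $\nabla\ell\cdot\nabla m+\ell m$ on linear forms induces a Euclidean norm $n_K(X)$ on Killing fields. It is equivariant under isometries. By homogeneity there is a constant $c>0$ such that $|K|/n_K$, $|\nabla\log n_K|$ and $|\Delta n_K|/n_K$ are at most $c$ for all $K\ne0$. The function $u_K:=-Ku/n_K$ is bounded on bounded time intervals, uniformly in $K$, and
\[
\partial_\tau u_K=\Delta u_K+2\nabla\log n_K\cdot\nabla u_K+(\Delta n_K/n_K)\,u_K .
\]
Let $p\ge0$ be a smooth $W$-invariant function which is proper on $C$ and has bounded gradient and Laplacian. A radial mollification of the distance from the orbit of $O$ will do. Choose $N>\sup(|\Delta p|+2c|\nabla p|)$.

If the lemma fails at a time $\tau_1$, then for small $\varepsilon>0$ the function
\[
\Xi:=e^{-2c\tau}u_K-\varepsilon(p+N\tau)
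\]
has a positive maximum over $K\in\mathcal K\setminus\{0\}$, $X\in C$ and $0\le\tau\le\tau_1$. It is attained at a positive time. Suppose that the maximum point $X$ lies on the plane $x_k=0$. Then $\pi_kKu=Ku$ at $X$, while $n_{\pi_kK}(X)<n_K(X)$ unless $K$ is even. So the maximizing field is even with respect to every face of $C$ through $X$. Consequently $\Xi$ is invariant under the corresponding reflections, and $X$ is a local maximum in $\HH$. At this point
\begin{align*}
0&\le(\partial_\tau-\Delta-2\nabla\log n_K\cdot\nabla)\,\Xi\\
&=e^{-2c\tau}(\Delta n_K/n_K-2c)\,u_K+\varepsilon(\Delta p+2\nabla\log n_K\cdot\nabla p-N)<0,
\end{align*}
a contradiction.
\end{proof}

For $i\ne j$ define $K_{ij}:=\frac12(a_j-a_i)\wedge w_j$. The group $S_4$ permutes these fields, and $K_{ji}=-K_{ij}$. For $i<j$ we have
\[
K_{ij}=(x_i+\cdots+x_{j-1})\wedge\big(2(x_j+\cdots+x_3)+x_4\big)\in\mathcal K .
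\]
By symmetry it follows that, for all $i\ne j$,
\begin{equation}\label{eq.Kij}
K_{ij}u\ge0\quad\text{on }F\cap\{a_i\le a_j\}.
\end{equation}
Formula \eqref{eq.Wedge} gives $K_{j4}=w\,\partial/\partial a_j$ in the coordinates $a_1,a_2,a_3$. In particular $K_{34}=Z_{34}=\partial_y$. So \eqref{eq.Kij} and the face rule yield
\begin{equation}\label{eq.yy}
u_{yy}\ge0\ \text{ on }F\cap\{y=0\},\qquad u_{yy}\le0\ \text{ on }F\cap\{y=1\}.
\end{equation}
Finally, $Z_{14}=K_{14}-K_{24}$ and $Z_{24}=K_{24}-K_{34}$ show that $\Phi_1\ge\Phi_2\ge\Phi_3\ge0$ on $C$. Let
\[
R:=\{a_1,a_2,a_3\le a_4,\ w\ge0\}
\]
be the union of the six images of $C$ under permutations of $a_1,a_2,a_3$. Then
\begin{equation}\label{eq.R}
\Phi_3\ge0\ \text{ on }R,\qquad Z_{14}u=w(\Phi_1-\Phi_2)\ge0\ \text{ on }R\cap\{a_1\le a_2\}.
\end{equation}

\section{Mixed Derivatives}

Our goal is the sign condition of Theorem~\ref{thm.Slepian} for $\Phi$ and $\Psi$. It is reached by three applications of the maximum principle, each of which supplies a boundary condition for the next.

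\begin{lem}\label{lem.First}
$K_{12}K_{34}u\le0$ on $F_0:=\{a_1\le a_2,\ a_3\le a_4,\ w_2\ge0,\ w_4\ge0\}$.
\end{lem}

\begin{proof}
Note that $F_0\subset F$ and $K_{12}=x_1\wedge w_2$, with $w_2=2x_2+2x_3+x_4$. By \eqref{eq.Gram},
\begin{equation}\label{eq.w2}
\la w_2,x_2\ra=1,\qquad\la w_2,x_3\ra=0,\qquad\la w_2,x_4\ra=-1 .
\end{equation}
Thus $K_{12}w=-x_1$. Also $K_{12}a_3=0$.

For $\tau=0$, the function $u$ is locally $1-f(a_1)$ or $1-f(a_3)$ on $F_0$. Then $K_{12}K_{34}u$ equals $0$ or $f'(a_3)x_1\le0$, respectively. By Lemma~\ref{lem.Max} it remains to examine the four faces.

On $x_1=0$ and on $x_3=0$, one of the two fields is odd and the other is even, so $K_{12}K_{34}u=0$.

On $w_4=0$ the non-negative function $K_{34}u$ vanishes and $K_{12}w\le0$. So the face rule applies.

The permutation $(13)(24)$ preserves $F_0$, interchanges $K_{12}$ with $K_{34}$, and maps the face $w_2=0$ to the face $w_4=0$. So we must show that $\partial_yK_{12}u\le0$ on the latter. By \eqref{eq.w2}, the field $K_{12}+Z_{14}$ is even in $y$. Hence $\partial_yK_{12}u=-\partial_yZ_{14}u$ for $y=0$, and this is non-positive by \eqref{eq.R} and the face rule.
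\end{proof}

Next we introduce the fields
\[
M_1:=(x+1)\partial_x+t\partial_t,\qquad M_2:=(x-1)\partial_x+t\partial_t,\qquad E_i:=M_i+y\partial_y .
\]
The dilations $E_i$ are Killing fields. Evaluation on $a_1,a_2,a_3$ shows that
\begin{gather*}
-E_1=\tfrac12(a_3-a_2)\wedge(a_1+a_2)=2(Z_{23}+Z_{24}),\\
-E_2=\tfrac12(a_3-a_1)\wedge(a_1+a_2),\qquad
K_{24}=-\tfrac y2M_1+\tfrac14(m-y^2)\partial_y,
\end{gather*}
where $m:=(x+1)^2+t^2$. Define
\[
A_0:=(M_2+1)M_1u,\qquad A:=(E_2+1)E_1u,\qquad B:=-E_2K_{24}u .
\]
The functions $A$ and $B$ solve the heat equation. Since $(E_2+1)E_1=(E_1+1)E_2$, the function $A$ is even in $x$ and in $y$. On a plane $y=k$ with integer $k$ we have $u_y=0$, and therefore
\begin{equation}\label{eq.Planes}
A=A_0+k^2u_{yy},\qquad B=\tfrac k2\Big(A_0-\tfrac12(m-k^2)\,u_{yy}\Big).
\end{equation}
On functions of $x$ and $t$ we have $\partial/\partial a_1=-\frac t2M_2$ and $\partial/\partial a_2=-\frac t2M_1$. Hence
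\begin{equation}\label{eq.Psi}
\Psi_{12}=\tfrac14t^2A_0\qquad(y=1).
\end{equation}

\begin{lem}\label{lem.Second}
$\Psi_{12}\le0$ on $R\cap\{y=1\}$.
\end{lem}

\begin{proof}
We study $B$ on $F_1$ and $A$ on $F_2$, where
\begin{align*}
F_1&:=\{a_1\le a_3,\ a_1\le a_4,\ a_2\le a_4,\ 0\le y\le2\}\subset F,\\
F_2&:=\{a_1\le a_3,\ a_2\le a_3,\ |y|\le1\}.
\end{align*}
For $\tau=0$, the function $u$ is locally a function of $a_1$ or of $a_2$ on both regions. The identities $E_1a_1=E_2a_2=E_2w=K_{24}a_1=0$ and $K_{24}a_2=w$ then give $A=B=0$.

\smallskip\noindent
{\bf Step 1.} We show that $B\le0$ on all faces of $F_1$ except $y=2$.

On $y=0$ and on $a_1=a_3$, one of the fields $E_2$, $K_{24}$ is odd and the other is even, so $B=0$.

On $a_2=a_4$ the function $K_{24}u$ vanishes. It is non-negative on $F_1$ by \eqref{eq.Kij}, and $-E_2(a_4-a_2)=a_1-a_3\le0$. The face rule gives $B\le0$.

On $a_1=a_4$ we have $a_2\le a_4=a_1\le a_3$. The permutation $2\mapsto1$, $4\mapsto2$, $1\mapsto3$, $3\mapsto4$ carries this face to $C\cap\{x_2=0\}$. It carries $K_{24}$ to $K_{12}$, and $-E_2$ to $x_3\wedge(a_1+a_3)=2L$, where
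\[
L:=x_3\wedge(x_2+x_4)=Z_{34}-Z_{23}.
\]
By \eqref{eq.Gram} and \eqref{eq.w2} we have $Lx_1=-\frac12x_3$ and $Lw_2=0$. So \eqref{eq.Wedge} gives
$2[L,K_{12}]=-x_3\wedge w_2=2Z_{23}-Z_{34}$, and $B$ is transformed into
\[
2LK_{12}u=2K_{12}K_{34}u-2K_{12}Z_{23}u+2Z_{23}u-Z_{34}u .
\]
On $C\cap\{x_2=0\}$ the first term is non-positive by Lemma~\ref{lem.First}, the third vanishes, and the fourth is non-positive by Lemma~\ref{lem.Slopes}. The second is non-positive by the face rule, since $K_{12}x_2=x_1+\frac12w_2\ge0$.

\smallskip\noindent
{\bf Step 2.} The region $F_2$ consists of $C$ and its mirror images under $x\mapsto-x$ and $y\mapsto-y$. On $C$ we have $E_1u\le0$, with equality on the face $a_2=a_3$, and $E_2(a_3-a_2)=a_2+a_3>0$. So the face rule and symmetry give $A\le0$ on all faces of $F_2$ except $y=\pm1$.

\smallskip\noindent
{\bf Step 3.} The remaining faces couple the two functions. If $(x,2,t)\in F_1$, then $(x,0,t)\in F_2$ and $m\ge4$. If $(x,1,t)\in F_2$, then this point lies in $F_1$ and $m\ge3$. In these two situations \eqref{eq.yy}, \eqref{eq.Planes} and periodicity give, respectively,
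\begin{equation}\label{eq.Couple}
B(x,2,t)\le A(x,0,t),\qquad A\le A_0\le2B\ \text{ at }(x,1,t).
\end{equation}
Let $\mu\ge0$ be the supremum of $\max(A,0)/h$ on $[0,\tau_1]\times F_2$. By Step~1, \eqref{eq.Barrier} and \eqref{eq.Couple}, Lemma~\ref{lem.Max} applies to $2B-\mu yh$. So
\begin{equation}\label{eq.Bbound}
2B\le\mu yh\quad\text{on }F_1 .
\end{equation}
Suppose that $\mu>0$. The supremum is then attained at a positive time. By \eqref{eq.Barrier} it is not attained in the interior of $F_2$. By Step~2 and symmetry, it is attained at a point with $y=1$ and $a_1,a_2<a_3=a_4$, which is interior to $F_1$. There $\mu h=A\le2B$, so equality holds in \eqref{eq.Bbound}. This is impossible, since $(\partial_\tau-\Delta)(2B-\mu yh)<0$.

Hence $\mu=0$ and $B\le0$ on $F_1$. Now \eqref{eq.Couple} and \eqref{eq.Psi} prove the lemma.
\end{proof}

\begin{lem}\label{lem.Third}
$\Phi_{ij}\le0$ on $R$ for $i\ne j$.
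\end{lem}

\begin{proof}
First consider the face $R\cap\{y=1\}$. There $\Phi_3=0$ and $\Phi_{33}=t^2u_{yy}\le0$. The numbers $\beta_i:=-\partial\kappa_2/\partial a_i$ are
\[
\beta_1=\tfrac14\big((x-1)^2+t^2-1\big),\qquad\beta_2=\tfrac14\big((x+1)^2+t^2-1\big),
\]
and both are at least $1/2$ on this face. Differentiating the identities $\Phi_3=0$ and $\Psi_1=\Phi_1$ along the face, we obtain
\[
\Phi_{13}=\beta_1\Phi_{33},\qquad\Phi_{23}=\beta_2\Phi_{33},\qquad\Phi_{12}=\Psi_{12}+\beta_1\beta_2\Phi_{33}.
\]
By Lemma~\ref{lem.Second} all three are non-positive. By symmetry the same holds on the faces $a_1=a_4$ and $a_2=a_4$ of $R$.

Thus $U:=w^2\Phi_{23}$ is non-positive on $\partial R$, and it vanishes for $\tau=0$. Moreover,
\[
K_{24}K_{34}u=U+\tfrac12(a_1+a_3)\Phi_3\ge U
\]
by \eqref{eq.R}, so that $U\le\mathrm{const}\cdot\omega^2$.

Let $\Theta:=\sum a_i\,\partial/\partial a_i$. By \eqref{eq.Chain}, the Laplacian is the sum of a constant coefficient operator and $\Theta(\Theta+2)$. Differentiating the heat equation twice gives $\partial_\tau\Phi_{23}=(\Delta+4\Theta+8)\Phi_{23}$. By \eqref{eq.Lin} we have $\nabla w\cdot\nabla=w\Theta$ and $\Delta w^2=2+8w^2$. Hence
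\[
(\partial_\tau-\Delta)U=-2\Phi_{23},
\]
which is negative where $U>0$. Lemma~\ref{lem.Max} gives $\Phi_{23}\le0$, and the other cases follow by symmetry.
\end{proof}

\section{Proof of the Main Theorem}

We now turn to an arbitrary packing. Every point of $\HH$ is sent to a point of $C$ by means of its three nearest half-spaces. The pull-back of $u$ under this map turns out to be a subsolution of the heat equation. Integration in time then produces the powers of the radii.

\subsection{Truncation}\label{sec.Trunc}

Let $\cP$ be a packing of the sphere with at least three disks, and let $X\in\HH$. Only finitely many of the numbers $a_D(X)$, $D\in\cP$, lie below any given bound. Arrange them in increasing order as $b_1\le b_2\le b_3\le\cdots$.

The three largest caps seen from $X$ are disjoint, and a spherical triangle has perimeter at most $2\pi$. So the sum of their angular radii is at most $\pi$, which means that $(b_1,b_2,b_3)$ satisfies \eqref{eq.Range}.

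Put $\kappa_0:=1/\sqrt2$ and $\kappa_1(a):=-a+2\sqrt{(1+a^2)/3}$. Then $a+\kappa_1(a)>0$. The difference $\kappa_1(a)-a$ has the sign of $\kappa_0-a$. For $a+a'>0$, the difference $\kappa_2(a,a')-a'$ has the sign of $\kappa_1(a)-a'$. Define successively
\[
\hat b_1:=\min(b_1,\kappa_0),\qquad\hat b_2:=\min\big(b_2,\kappa_1(\hat b_1)\big),\qquad\hat b_3:=\min\big(b_3,\kappa_2(\hat b_1,\hat b_2)\big).
\]
We call the index $i$ \emph{truncated} if $\hat b_i$ equals the second entry of its minimum. The sign relations show that $\hat b_1\le\hat b_2\le\hat b_3$, that $b_i=b_{i+1}$ implies $\hat b_i=\hat b_{i+1}$, and that all indices following a truncated one are truncated.

Consequently $\hat b_1,\hat b_2,\hat b_3$ are the coordinates of a point $Y(X)\in C$, which depends continuously on $X$. If $k$ is the number of indices which are not truncated, then $a_{k+1}=\cdots=a_4$ at $Y(X)$.

\begin{lem}\label{lem.Tie}
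If $b_3=b_4$, then the index $3$ is truncated.
\end{lem}

\begin{proof}
Otherwise $b_3=b_4<\kappa:=\kappa_2(b_1,b_2)$. Let $Y^*\in C$ be the point where $(a_1,\ldots,a_4)=(b_1,b_2,\kappa,\kappa)$, and put $p_i:=w_i(Y^*)\ge0$. Here $p_3=p_4=\frac12(b_1+b_2)>0$. By Descartes' relation, $\ell^*:=\sum p_ia_i$ satisfies $\la\ell^*,\ell^*\ra=-4$ and $\ell^*(Y^*)=2$.

Shrink the third and the fourth disk of $\cP$ until $b_3=b_4=\kappa-\varepsilon$, with small $\varepsilon>0$. Let $\ell$ be the combination of the forms of the four disks with the same coefficients $p_i$. The disks are disjoint, so $\la\ell,\ell\ra\le-4$, while $0<\ell(X)<2$. Then \eqref{eq.Lin} gives $|\nabla\ell|^2<0$ at $X$, which is absurd.
\end{proof}

\subsection{Comparison of Heat Flows}

\begin{thm}\label{thm.Heat}
Let $\cP$ be a packing of the sphere with at least three disks. Then
\[
Q_\cP(\tau,X)\le Q_\cA\big(\tau,Y(X)\big)\qquad\text{for all }X\in\HH\text{ and }\tau>0 .
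\]
\end{thm}

\begin{proof}
Put $v(\tau,X):=u(\tau,Y(X))$ and $\chi(a):=\Psi(a,\kappa_1(a))$. For $k=3,2,1,0$, respectively, $v$ equals
\[
\Phi(b_1,b_2,b_3),\qquad\Psi(b_1,b_2),\qquad\chi(b_1),\qquad u(O).
\]
So locally $v$ is a continuous selection from finitely many smooth functions, which correspond to the value of $k$ and to the choice and order of the disks.

If the index $i$ is truncated, then $\Phi_i=0$ at $Y(X)$. Indeed, $\Phi_3=0$ for $y=1$, and $\Phi$ is symmetric. Hence in all cases the selected function has gradient $\sum_{i\le3}\Phi_i(Y(X))\nabla b_i$. This expression does not depend on how ties are broken: we have $\Phi_i=\Phi_{i+1}$ if $b_i=b_{i+1}$ with $i\le2$, and $\Phi_3=0$ if $b_3=b_4$ by Lemma~\ref{lem.Tie}.

It follows that $v$ is continuously differentiable. Its gradient is again a continuous selection from smooth functions, so it is locally Lipschitz. Almost everywhere, $\Delta v$ is the Laplacian of the selected function.

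Let $\gamma_{ij}\le-1$ be the products of the forms of the selected disks. We compare \eqref{eq.Chain} at $X$ with the same formula at $Y(X)$, where these products are $-1$. Below, all derivatives of $u$ are taken at $Y(X)$.

\smallskip\noindent
{\bf Case $k=3$.} By Lemma~\ref{lem.Third},
\[
\Delta v=\Delta u+2\sum_{i<j}(\gamma_{ij}+1)\Phi_{ij}\ge\Delta u .
\]

\noindent
{\bf Case $k=2$.} The function $\Psi(a_1,a_2)=u(x,1,t)$ has Laplacian $\Delta u-t^2u_{yy}$ on $y=1$. By \eqref{eq.yy} and Lemma~\ref{lem.Second},
\[
\Delta v=\Delta u-t^2u_{yy}+2(\gamma_{12}+1)\Psi_{12}\ge\Delta u .
\]

\noindent
{\bf Case $k=1$.} The point $Y(X)$ lies on the geodesic $x_2=x_3=0$. The function $u-\chi(a_1)$ vanishes on this geodesic and is invariant under the rotation $\sigma_2\sigma_3$ of order three about it. So its gradient vanishes there, and its Hessian is a multiple of the metric of the normal plane. This plane contains $\partial_y$, and $a_1$ does not depend on $y$. Hence $\Delta v=\Delta u-2t^2u_{yy}\ge\Delta u$.

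\smallskip\noindent
{\bf Case $k=0$.} At $O$ the symmetry under $S_4$ forces the gradient of $u$ to vanish and its Hessian to be a multiple of the metric. Hence $\Delta u=3t^2u_{yy}\le0=\Delta v$.

\smallskip
In all cases $\Delta v\ge\partial_\tau v$. So $v$ is a bounded continuous subsolution of the heat equation in the sense of distributions. Its initial value is $1-f(\hat b_1)=1-\sum_\cP f(a_D)$. By the comparison principle for bounded subsolutions (a radial mollification reduces it to the smooth case),
\[
u(\tau,Y(X))\le1-\sum_{D\in\cP}P_\tau\big(f(a_D)\big)(X).
\]
Letting $f$ increase to the indicator function of $(-\infty,0)$ proves the theorem.
\end{proof}

\subsection{From Heat to Radii}

The circle through the three vertices of $T$ encloses $T$. Let $\Omega$ be the open half-space over the exterior of this circle. For a packing $\cP$ of $T$ put
\[
J:=Q_{\cA_T}-Q_\cP .
\]

\begin{lem}\label{lem.Deficit}
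If $\cP\ne\cA_T$, then $J(\tau,X)>0$ for all $\tau>0$ and $X\in\Omega$.
\end{lem}

\begin{proof}
The statement is M\"obius invariant. So we may assume that $T$ is the interstice of $D_1,D_2,D_3$ in $\{y<0\}$ and that $\Omega=\{y>0\}$. A disk $D\subset T$ with center $z_0=x_0+iy_0$ and radius $r$ satisfies $|x_0|\le1-r$, $|z_0|\ge1+r$ and $y_0<0$. By \eqref{eq.aD}, on $\Omega$ we have
\[
2rt(a_D-a_3)\ge(1-r)(x^2-2|x|)+(1+r)^2-r^2+r\ge4r>0 .
\]
The reflections $\sigma_1$ and $\sigma_2$ preserve $T$ and $\Omega$, so $a_D$ exceeds $a_1$ and $a_2$ as well.

Let $\cP^*$ be the packing obtained from $\cA$ by replacing $\cA_T$ with $\cP$. At a point $X\in\Omega$, the packings $\cP^*$ and $\cA$ have the same numbers $b_1,b_2,b_3$. By Lemma~\ref{lem.Order}, $Y(X)$ is then the point of $C$ which is equivalent to $X$ under $W$. Theorem~\ref{thm.Heat} gives $Q_{\cP^*}\le Q_\cA$ at $X$, that is, $J\ge0$ on $\Omega$.

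Suppose that $J$ vanishes at some point of $\Omega$ and some positive time. By the strong maximum principle it vanishes on $\Omega$ at all earlier times, and by analyticity in $X$ it does so on all of $\HH$. Letting $\tau\to0$, we see that $\cP$ and $\cA_T$ have the same half-spaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.Main}]
Assume that $\cP\ne\cA_T$, and that the sum over $\cP$ under consideration is finite. We prove the strict inequalities. In case (iii) put $s=2$. Let
\[
\lambda:=s(2-s),\qquad g_s(\rho):=\frac{e^{-(s-1)\rho}}{\cosh\rho}.
\]

We first compute the contribution of one disk. For functions of $\rho=\rho_D$ we have $\Delta(\varphi/\cosh\rho)=(\varphi''-\varphi)/\cosh\rho$. So $g_2/2$ is bounded and harmonic; it is the visual measure of $D$. Therefore
\[
P_\tau\mathbf 1_{\{\rho<0\}}=\tfrac12g_2-k_\tau,\qquad k_\tau:=P_\tau\Big(\frac{\operatorname{sign}(\rho)\,e^{-|\rho|}}{2\cosh\rho}\Big).
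\]
The function $k_\tau\cosh\rho$ is $e^{-\tau}$ times the one-dimensional heat flow of $\frac12\operatorname{sign}(\rho)e^{-|\rho|}$. In particular $k_\tau>0$ for $\rho>0$. Since $1-\lambda=(s-1)^2$, integration against $e^{\lambda\tau}$ amounts to inverting $(s-1)^2-\partial_\rho^2$. For $\rho>0$ this gives
\begin{equation}\label{eq.Resolvent}
\int_0^\infty e^{\lambda\tau}k_\tau\,d\tau=\frac{g_2-g_s}{2s(s-2)},
\end{equation}
where the right-hand side is to be read as $\rho g_2/4$ for $s=2$.

On $\Omega$ we have $\rho_D>0$ for all $D\subset T$, and
\[
J=\tfrac12\Big(\sum_{\cA_T}g_2-\sum_\cP g_2\Big)+\sum_\cP k_\tau-\sum_{\cA_T}k_\tau .
\]
The first term vanishes if $\cP$ is complete. If $s>2$, then $\lambda<0$, and this term can be integrated against $e^{\lambda\tau}$ in any case. So \eqref{eq.Resolvent} and Tonelli's theorem show that $I:=\int_0^\infty e^{\lambda\tau}J\,d\tau$ equals
\[
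\frac{\sum_{\cA_T}g_s-\sum_\cP g_s}{2s(s-2)}\quad(s\ne2),\qquad
\frac14\Big(\sum_\cP\rho_Dg_2-\sum_{\cA_T}\rho_Dg_2\Big)\quad(s=2).
\]

Let $X_t=(0,0,t)$ with $t\to\infty$. By \eqref{eq.aD}, uniformly for $D\subset T$,
\[
\rho_D(X_t)=\log(t/r_D)+O(t^{-2}),\qquad g_s(\rho_D)=2(r_D/t)^s\big(1+O(t^{-2})\big).
\]
Consequently $t^sI(X_t)$ converges to
\[
\frac{\sum_{\cA_T}r_D^s-\sum_\cP r_D^s}{s(s-2)}\quad(s\ne2),\qquad
\frac12\Big(\sum_\cP r_D^2\log\frac1{r_D}-\sum_{\cA_T}r_D^2\log\frac1{r_D}\Big)\quad(s=2).
\]
For $s=2$ the terms with $\log t$ cancel, because both packings are complete. It remains to prove that the limit is positive.

Let $p_\tau$ be the heat kernel, and let $X'\mapsto X''$ be the reflection in $\partial\Omega$. Since $J\ge0$ on $\overline\Omega$, comparison with the heat flow in $\Omega$ with zero boundary values gives
\[
J(1+\tau,X)\ge\int_\Omega\big(p_\tau(X,X')-p_\tau(X,X'')\big)J(1,X')\,dX' .
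\]
The integrand is non-negative. Moreover
\[
\int_0^\infty e^{\lambda\tau}p_\tau\,d\tau=\frac{e^{-(s-1)d}}{4\pi\sinh d}.
\]
At the pair $(X_t,X')$ this is asymptotic to $(t'/t)^s/2\pi$, where $t'$ is the height of $X'$. The height $t''$ of $X''$ is smaller than $t'$. By Fatou's lemma and Lemma~\ref{lem.Deficit},
\[
\lim_{t\to\infty}t^sI(X_t)\ge\frac{e^\lambda}{2\pi}\int_\Omega\big((t')^s-(t'')^s\big)J(1,X')\,dX'>0 .\qedhere
\]
\end{proof}

\section{Concluding Remarks}\label{sec.Remarks}

Theorem~\ref{thm.Heat} also has consequences for packings without a prescribed boundary. Here is the most symmetric one. For a cap $D$ on the unit sphere, let $|D|$ be its area and $\theta_D$ its angular radius.

\begin{thm}\label{thm.Sphere}
Consider the packings of the unit sphere by at least three caps with $\theta_D\le\arctan\sqrt2$. For every $s>2$, the Apollonian packing generated by four congruent caps maximizes
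\[
\sum|D|\tan^{s-2}(\theta_D/2).
\]
For $1<s<2$ it minimizes this sum among the complete ones.
\end{thm}

Indeed, if $X$ is the center of the ball, then $Y(X)=O$ and $2\pi g_s(\rho_D)=|D|\tan^{s-2}(\theta_D/2)$. It suffices to integrate the inequality of Theorem~\ref{thm.Heat} by means of \eqref{eq.Resolvent}. Without the restriction on the radii, the same argument compares $\cP$ with $\cA$ as seen from $Y(X)$. If some cap is at least a hemisphere, its contributions to the two sides agree and are cancelled first.

Let $N_\cP(R)$ be the number of disks of radius at least $1/R$. Oh and Shah \cite{OS} proved that $N_{\cA_T}(R)\sim c_TR^\delta$. Multiplying Theorem~\ref{thm.Main}(ii) by $s-\delta$ and letting $s\downarrow\delta$, we get
\[
\limsup_{R\to\infty}R^{-\delta}N_\cP(R)\ge c_T
\]
for every complete packing of $T$. So the Apollonian packing is extremal for the leading constant as well as for the exponent.

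Two natural questions are not settled here. The first is of Malfatti type (see \cite{ABB}): for each fixed $n$, do the $n$ largest disks of $\cA_T$ cover more area than any other $n$ disks in $T$? This would require a sharp cutoff in the radius, whereas the heat flow provides only smooth ones. The second is the analogue of Theorem~\ref{thm.Main} for balls in three dimensions. The cone argument of Lemma~\ref{lem.Slopes} carries over, but the proof of Lemma~\ref{lem.Second} is specific to the plane.

\section*{Glossary}

\begin{tabbing}\hspace*{30mm}\=\kill
$\cA$, $\cA_T$ \> the model Apollonian packing, and the Apollonian packing of $T$\\
$a_D$, $\rho_D$ \> linear form of a disk, and signed distance from its plane\\
$b_i$, $\hat b_i$ \> the smallest values of $a_D(X)$, and their truncations\\
$C$, $F$, $R$ \> the chamber, and unions of $24$ and of $6$ of its images\\
$K_{ij}$, $Z_{ij}$, $E_i$ \> Killing fields along which $u$ is differentiated\\
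$Q_\cP$ \> heat flow of the union of the half-spaces of $\cP$\\
$u$, $\Phi$, $\Psi$ \> the model solution, in coordinates, and on the plane $y=1$\\
$w_j$, $x_i$ \> linear forms defining the faces of $F$ and of $C$\\
$Y(X)$ \> the point of $C$ with coordinates $\hat b_1,\hat b_2,\hat b_3$
\end{tabbing}

\end{document}
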